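# Boundary regularity and absence of boundary branch points for the anisotropic Plateau problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study discs in $\mathbb R^3$ that span a smooth closed curve and are critical for an anisotropic surface energy. The energy density is smooth and elliptic, may depend on position, and need not be even. By writing the equilibrium equation with the surface energy matrix of Li and Bao, and normalizing this matrix at two opposite normals, we show that every continuous conformal critical point is of class $W^{2,p}$ up to the boundary for some $p>2$ and has finitely many branch points. This removes the perfect dominance hypothesis from the boundary regularity theorem of Hildebrandt and von der Mosel, for smooth data in three dimensions. We then show that minimizers have no boundary branch points, and are in fact $C^\infty$ immersions of the closed disc.

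## 1. Introduction

The energy of an interface in a crystal depends on the direction of its normal and, in an inhomogeneous material, on its position. The basic equilibrium question for such an interface is Plateau's problem: find a disc of least energy spanning a given wire. Weak solutions are known to exist. This paper concerns how they attach to the wire.

Let $B$ be the unit disc with coordinate $w=u+iv$, and let $\Gamma\subset\mathbb R^3$ be an oriented, embedded, closed $C^\infty$ curve. The energy of $X:B\to\mathbb R^3$, also called a Cartan functional, is
$$W(X)=\int_B\gamma(X,X_u\times X_v)\,du\,dv. \tag{1.1}$$
We assume that $\gamma(x,\nu)$ is $C^\infty$ for $\nu\ne0$, positively homogeneous of degree one in $\nu$, and that for some $c_1,c_2>0$,
$$c_1|\nu|\le\gamma(x,\nu)\le c_2|\nu|,\qquad \gamma_{\nu\nu}(x,n)\ \text{is positive definite on } n^\perp\ \text{ for } |n|=1. \tag{1.2}$$
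The second condition is the three-dimensional form of weak anisotropy. Examples are the area density $|\nu|$, sums of Riemannian norms, and the support function of any smooth, positively curved convex body with the origin in its interior.

A map $X$ is *conformal* if $|X_u|=|X_v|$ and $X_u\cdot X_v=0$ a.e. An *equilibrium* is a nonconstant conformal map $X\in H^1(B)\cap C^0(\overline B)$ such that
$$X(\partial B)\subset\Gamma,\qquad \frac{d}{ds}W(X+s\phi)\Big|_{s=0}=0\quad\forall\phi\in C_c^\infty(B,\mathbb R^3). \tag{1.3}$$
Let $\mathcal C(\Gamma)$ consist of the maps in $H^1(B)\cap C^0(\overline B)$ that send $\partial B$ onto $\Gamma$ weakly monotonically and with the given orientation. A *minimizer* is a conformal map that minimizes $W$ in $\mathcal C(\Gamma)$. Hildebrandt and von der Mosel [19] proved that minimizers exist under (1.2). Every minimizer is an equilibrium.

For the area functional, smoothness up to the boundary goes back to Hildebrandt [18] and Nitsche [22]. Interior branch points of minimizers, i.e. zeros of $\nabla X$, were excluded by Osserman [23], Alt [1] and Gulliver [12]. Boundary branch points are harder. Gulliver and Lesley [15] excluded them for analytic $\Gamma$, and Gulliver [13] excluded the false ones. For $C^\infty$ curves, two sheets of a minimal disc can have contact of infinite order at a boundary branch point [14], and this case long remained open. It is addressed, for area, in the recent preprints of Gao [9] and Guo [17].

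Much less is known in the anisotropic case. White [26] found smooth embedded minimizers for even densities when $\Gamma$ lies on the boundary of a convex body, and De Rosa, Halavati and Wang [6] minimize even energies in isotopy classes. Without evenness, embedded minimizers need not exist [24]. For general curves, the closest result is that of Hildebrandt and von der Mosel [20]: minimizers belong to $H^2(B)\cap C^{1,\alpha}(\overline B)$ if $\Gamma$ is $C^4$ and $\gamma$ has a *perfect dominance function*. This is a uniformly convex, 2-homogeneous majorant of the integrand in (1.1), of class $C^2$ away from zero, that agrees with the integrand exactly on conformal matrices. Such a function need not exist (Remark 2.1), and [20] does not exclude branch points.

Our aim is to settle both boundary questions for every density satisfying (1.2):

1. Every equilibrium belongs to $W^{2,p}(B)\subset C^{1,1-2/p}(\overline B)$ for some $p>2$, and is a smooth immersion outside finitely many points of $\overline B$ (Theorem 4.1).
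2. Every minimizer is a $C^\infty$ immersion of $\overline B$ (Theorem 5.1).

The boundary arguments need interior counterparts, which we prove alongside them.

The main tool comes from numerical analysis. Li and Bao [21] wrote the weighted curvature vector of a curve in conservative form with a positive definite, nonsymmetric *surface energy matrix*; its version for surfaces is due to Bao and Li [3]. We normalize this matrix so that each height function of an equilibrium becomes the real part of a quasiregular map. An anisotropic equilibrium cannot in general be continued by reflection across a straight boundary, but the maps for directions normal to that boundary can.

Section 2 gives the conservative formulation and an energy estimate. Section 3 proves $C^{1,\alpha}$ regularity up to the boundary, and Section 4 describes the branch points. Section 5 treats minimizers, and Section 6 concludes.

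## 2. A conservative formulation and its properties

In this section we rewrite (1.3) with the surface energy matrix and derive an energy estimate and a compactness lemma. Constants $c,C>0$ are uniform for $x_0$ in a compact set. From Section 3.3 on they may also depend on $\Gamma$ and $X$.

### 2.1. The formulation

For a conformal $3\times2$ matrix $P=(P_1,P_2)$, put $E=|P_1|^2$ and $n=P_1\times P_2/E$. If $P=0$, let $n$ be any unit vector. Then
$$PP^T=E(I-nn^T),\qquad |m^TP|^2=E\,|m\times n|^2\quad\text{for }|m|=1. \tag{2.1}$$
Let $\xi=\gamma_\nu$ be the Cahn–Hoffman vector, so that $\xi(x,n)\cdot n=\gamma(x,n)$. The surface energy matrix [21, 3] is
$$G(x,n)=\gamma I-n\xi^T+\xi n^T.$$
Since $P_2=n\times P_1$, we have
$$GP=(\gamma I-n\xi^T)P=(P_2\times\xi,\ \xi\times P_1). \tag{2.2}$$
We may differentiate under the integral in (1.3), because the integrand is $O(s^2)$ where $\nabla X=0$. By (2.2), the result is
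$$\operatorname{div}\big(G(X,n)\nabla X\big)=E\,\gamma_x(X,n). \tag{2.3}$$
This equation is invariant under holomorphic changes of $w$. Near a boundary point we therefore work on a half-disc.

### 2.2. The normalized matrix

Fix $x_0$, drop it from the notation, and let $m$ be a unit vector. Put
$$o=\tfrac12\big(\xi(m)+\xi(-m)\big),\qquad e=\tfrac12\big(\xi(m)-\xi(-m)\big),\qquad \tilde\gamma(\nu)=\gamma(\nu)-o\cdot\nu,\qquad\tilde\xi=\xi-o.$$
Let $G_m(n)$ be the surface energy matrix of $\tilde\gamma$. Since $\tilde\xi(\pm m)=\pm e$,
$$G_m(m)=G_m(-m)=(e\cdot m)I-me^T+em^T=:\overline G_m.$$

**Lemma 2.1 (Normalization).** *The matrix $\overline G_m$ is uniformly positive definite. The matrix $H_m(n)=\overline G_m^{-1}G_m(n)$ satisfies $H_{-m}=H_m$ and, for every conformal $P$ with normal $n$,*
$$|(H_m(n)-I)P|\le C|m^TP|,\qquad \big(m^TH_m(n)P\big)\cdot\big(m^TP\big)\ge c\,|m^TP|^2. \tag{2.4}$$
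*For every conformal $H^1$ map $Z$,*
$$\operatorname{div}\big(G(n)\nabla Z\big)=\overline G_m\operatorname{div}\big(H_m(n)\nabla Z\big). \tag{2.5}$$

*Proof.* By (1.2), $\gamma-\lambda|\cdot|$ is convex for some $\lambda>0$. Its supporting planes at $\pm m$ give
$$\tilde\gamma(n)\mp e\cdot n\ge\lambda(1\mp m\cdot n).$$
Adding the two inequalities gives $\tilde\gamma(n)\ge\lambda$. In particular $e\cdot m\ge\lambda$, which proves positive definiteness. They also give
$$\tilde\gamma(n)-|e\cdot n|\ge\tfrac\lambda2|m\times n|^2.$$
Convexity of $\tilde\gamma$ gives $\pm\tilde\xi(n)\cdot m\le\tilde\gamma(\pm m)=e\cdot m$. Since $e^T\overline G_m=|e|^2m^T$, it follows from (2.1) and (2.2) that
$$\big(m^TH_m(n)P\big)\cdot(m^TP)=\frac{E}{|e|^2}\Big[\tilde\gamma(n)\,e\cdot m-(e\cdot n)\,\tilde\xi(n)\cdot m\Big]\ge\frac{\lambda^2}{2|e|^2}|m^TP|^2.$$
The first bound in (2.4) holds because $H_m$ is smooth and $H_m(\pm m)=I$. Finally, $(G-G_m)\nabla Z=(Z_v\times o,\,o\times Z_u)$ is divergence free. ∎

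For even $\gamma$ we have $o=0$, and the bracket above is the quantity used by De Philippis, De Rosa and Ghiraldin [5] and by De Rosa and Tione [7].

**Remark 2.1.** A perfect dominance function $g$ restricts $\gamma$, whereas Lemma 2.1 does not. Indeed, $\sqrt g$ is convex, and $Dg(P)=G(n)P$ at conformal $P\neq0$. Rotate $P$ about $P_1$ through an angle $\theta$, and write $\gamma(\theta)$ for the density of the rotated normal. Convexity gives
$$2\sqrt{\gamma(0)\gamma(\theta)}\ge\gamma(0)(1+\cos\theta)+\gamma'(0)\sin\theta.$$
Hence $\gamma+\gamma''\ge(\gamma')^2/(2\gamma)$ along great circles. This fails for $\sqrt{\nu_1^2+\nu_2^2+10\nu_3^2}$ on a meridian at latitude $\pi/4$, and so for all $C^2$-nearby densities.

### 2.3. Energy estimate and compactness

We treat two cases together.

- *Interior case.* Here $D_r=B_r$ and $\Pi=I$. The *comparison maps* $\ell$ are all affine maps $\mathbb R^2\to\mathbb R^3$.
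- *Boundary case.* Here $D_r=B_r\cap\{v>0\}$ and $\Pi=I-\tau\tau^T$ for a unit vector $\tau$. The comparison maps are $\ell=av$ with $a\perp\tau$.

Let $S$ be the set of unit vectors with $\Pi m=m$. In both cases, for each $\ell$ there is $m\in S$ with $m^T\nabla\ell=0$.

For $0\le\varepsilon\le\frac12$, an *$\varepsilon$-solution at $x_0$* is a pair $Z,U\in H^1(D_1,\mathbb R^3)$ as follows. The map $Z$ is conformal, with normal $n$. In the interior case $U=Z$. In the boundary case $U=\Pi U$, and $U=0$ on $\{v=0\}$. Finally, for some $f$ and $g$,
$$\begin{gathered}\operatorname{div}\big(G(x_0,n)\nabla Z+f\big)=g\quad\text{in }D_1,\\ |f|+|\nabla U-\Pi\nabla Z|\le\varepsilon|\nabla Z|,\qquad(1+|Z|+|U|)\,|g|\le\varepsilon|\nabla Z|^2.\end{gathered} \tag{2.6}$$
No boundary condition is imposed on $\tau\cdot Z$. By (2.1), $|\Pi\nabla Z|^2\ge\frac12|\nabla Z|^2$, so $|\nabla Z|\le5|\nabla U|$.

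**Lemma 2.2 (Energy estimate).** *For every $\varepsilon$-solution, comparison map $\ell$ and $\eta\in C_c^\infty(B_1)$,*
$$\int_{D_1}\eta^2|\nabla(U-\ell)|^2\le C\int_{D_1}|\nabla\eta|^2|U-\ell|^2+C\varepsilon\Big(1+\sup_{D_1}|\ell|\Big)\int_{D_1}\eta^2|\nabla Z|^2. \tag{2.7}$$
*In the boundary case the interior version also holds if $\eta\in C_c^\infty(D_1)$.*

*Proof.* Choose $m\in S$ with $m^T\nabla\ell=0$, and put
$$Q=\Pi\nabla Z-\nabla\ell,\qquad T=\Pi H_m(n)\nabla Z-\nabla\ell.$$
By (2.4), $|T-Q|\le C|m^TQ|$ and $(m^TT)\cdot(m^TQ)\ge c|m^TQ|^2$. For a large fixed $\Lambda$ we get
$$|T|\le C|Q|,\qquad T:(I+\Lambda mm^T)Q\ge\tfrac12|Q|^2.$$
By (2.5) and (2.6), $\operatorname{div}(T+\Pi\overline G_m^{-1}f)=\Pi\overline G_m^{-1}g$. Test this with $\eta^2(I+\Lambda mm^T)(U-\ell)\in H_0^1(D_1)$, which is justified by truncation and the bound on $g$. Since $|Q-\nabla(U-\ell)|\le\varepsilon|\nabla Z|$, Young's inequality yields (2.7). ∎

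**Lemma 2.3 (Compactness).** *Let $(Z_j,U_j)$ be $\varepsilon_j$-solutions at $x_j$, with $\varepsilon_j\to0$, $x_j\to x_0$ and $\Pi_j\to\Pi$. Suppose that they converge weakly in $H^1(D_1)$ to $(Z,U)$. Then they converge strongly in $H^1(D_r)$ for each $r<1$, and $(Z,U)$ is a $0$-solution at $x_0$.*

*Proof.* Let $B'\subset B''\Subset D_1$ be concentric discs of radii $s$ and $2s$. Let $\ell$ be affine, with $Z-\ell$ and its gradient of mean zero on $B''$. Weak convergence, (2.7) and Poincaré's inequality give
$$\limsup_j\int_{B'}|\nabla(Z_j-Z)|^2\le\limsup_j\int_{B'}|\nabla(Z_j-\ell)|^2\le C\int_{B''}|\nabla Z-\nabla\ell|^2.$$
Cover a compact subset of $D_1$ by such discs with bounded overlap. The sum of the right-hand sides tends to zero with $s$, by continuity of translations in $L^2$. This proves strong convergence on compact subsets.

In the boundary case, take $\ell=0$ in (2.7) and a cutoff supported in $\{|v|<2s\}$. For small $s$,
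$$\limsup_j\int_{D_r\cap\{v<s\}}|\nabla U_j|^2\le\frac{C}{s^2}\int_{D_1\cap\{v<2s\}}|U|^2\le C\int_{D_1\cap\{v<2s\}}|\nabla U|^2.$$
So no energy concentrates on $\{v=0\}$. We may now pass to the limit in (2.6), since $(x,P)\mapsto G(x,n)P$ is continuous on conformal matrices and grows linearly. ∎

## 3. Regularity up to the boundary

In this section we prove that equilibria are $C^{1,\alpha}$ on $\overline B$. Write $\langle\cdot\rangle_r$ for the mean over $D_r$, and define the mean energy and the excess by
$$\mathcal E(r)=\langle|\nabla U|^2\rangle_r,\qquad\Phi(r)=\min_\ell\,\langle|\nabla U-\nabla\ell|^2\rangle_r.$$
If $A(r)$ denotes the minimizing gradient, then for $0<\theta\le1$,
$$\mathcal E(r)=|A(r)|^2+\Phi(r),\qquad|A(\theta r)-A(r)|\le\theta^{-1}\Phi(r)^{1/2}. \tag{3.1}$$
An $\varepsilon$-solution is *normalized* if $\mathcal E(1)=1$ and $\langle Z\rangle_1=0$. Normalized solutions are bounded in $H^1(D_1)$.

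### 3.1. Decay of a small excess

The first step is a blow-up argument of the type introduced by Evans [8].

**Lemma 3.1.** *There are $\theta_1\in(0,\frac14]$ and $\kappa>0$ such that every normalized $\varepsilon$-solution with $\Phi(1)\le\kappa$ and $\varepsilon\le\kappa\Phi(1)$ satisfies $\Phi(\theta_1)\le\frac14\Phi(1)$.*

*Proof.* Consider normalized $\varepsilon_j$-solutions with $0<s_j^2=\Phi_j(1)\to0$ and $\varepsilon_j/s_j^2\to0$. It suffices to show that, along a subsequence,
$$\limsup_j\Phi_j(\theta)/s_j^2\le C\theta^2\qquad(0<\theta\le\tfrac14), \tag{3.2}$$
with $C$ independent of the sequence.

Let $\ell_j$ be optimal comparison maps, of mean zero in the interior case. Choose $m_j\in S_j$ with $m_j^T\nabla\ell_j=0$. We may assume that $x_j,\Pi_j,\ell_j,m_j$ converge to $x_0,\Pi,\ell,m$, and that
$$V_j=(U_j-\ell_j)/s_j\rightharpoonup V\quad\text{in }H^1(D_1).$$
Then $m_j^T\nabla Z_j/s_j\rightharpoonup\nabla h$ in $L^2$, where $h=m\cdot V$.

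By Lemma 2.3, we may assume that $Z_j$ converges strongly on each $D_r$, $r<1$, to a $0$-solution $Z$ with $m^T\nabla Z=0$. By (2.4) and (2.5), $Z$ is harmonic. Being planar and conformal, it is holomorphic or antiholomorphic. Since $\Pi\nabla Z=\nabla\ell\ne0$, the gradient $\nabla Z$ is a constant matrix $P_0\ne0$. After changing the signs of the $m_j$, its normal is $m$.

Let $P$ be conformal and near $P_0$, let $m'$ be near $m$, and put $q=m'^TP$. By (2.1), $n-m'=-Pq^T/E+O(|q|^2)$. Hence there is a constant linear map $\mathcal R$ with
$$(H_{m'}(n)-I)P=\mathcal R(q)+o(|q|)\quad\text{as }(x,m',P)\to(x_0,m,P_0).$$
Applying (2.4) to small rotations of $P_0$ gives
$$|\mathcal R(q)|\le C|q|,\qquad\big(q+m^T\mathcal R(q)\big)\cdot q\ge c|q|^2.$$
The remainder above is at most $C|q|$ for all conformal $P$, and $\nabla Z_j\to P_0$ in measure. We may therefore use (2.5), apply $\Pi_j$, divide by $s_j$ and pass to the limit in (2.6):
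$$\Delta V+\operatorname{div}\big(\Pi\mathcal R(\nabla h)\big)=0.$$
In the boundary case, $V=0$ on $\{v=0\}$.

The $m$-component of this system is a scalar elliptic equation for $h$ with constant coefficients. The other components are then Poisson equations. Thus $|V-\ell'|\le C|w|^2$ on $D_{1/2}$ for some comparison map $\ell'$. Apply (2.7) with $\ell_j+s_j\Pi_j\ell'$ and a cutoff between $B_\theta$ and $B_{2\theta}$. Since $V_j\to V$ in $L^2$, we obtain (3.2). ∎

### 3.2. Tangent maps

We use the following facts about planar quasiregular maps [2]. They satisfy interior Caccioppoli and Hölder estimates. A nonconstant one obeys the argument principle. If it vanishes at $0$, it has the form $F=\chi^d$ near $0$, with $\chi$ quasiconformal and $d\ge1$.

By compactness of normalized quasiconformal maps, every sequence $r_j\to0$ therefore has a subsequence along which
$$F(r_jw)/F(r_j)\to\chi_*(w)^d\quad\text{locally uniformly in }\mathbb C, \tag{3.3}$$
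where $\chi_*$ is a homeomorphism of $\mathbb C$ fixing $0$. In particular, for each fixed $R$, the norm $\|\nabla F\|_{L^2(B_{Rr})}$ is comparable to $|F(r)|$ as $r\to0$.

**Lemma 3.2.** *Every $0$-solution satisfies $\liminf_{r\to0}\Phi(r)=0$.*

*Proof.* We may assume that $Z$ is not constant.

*Step 1: an odd family of quasiregular maps.* For $m\in S$ put $h_m=m\cdot U$. By (2.5) there is $k_m\in H^1(D_1)$ with
$$(\partial_vk_m,-\partial_uk_m)=m^TH_m(n)\nabla Z.$$
By (2.4), $F_m=h_m+ik_m$ satisfies $|\nabla F_m|^2\le C\det\nabla F_m$, so it is quasiregular. In the boundary case $h_m=0$ on $\{v=0\}$, and $F_m(\bar w)=-\overline{F_m(w)}$ extends $F_m$ quasiregularly to $B_1$.

Subtract constants so that $F_m(0)=0$. Then $F_{-m}=-F_m$. Moreover, $F_m$ depends continuously on $m$ in $H^1$, and hence locally uniformly.

*Step 2: tangent maps exist.* Applying the comparability after (3.3) to an orthonormal basis in $S$ gives $0<\mathcal E(Rr)\le C_R\,\mathcal E(r)$ for small $r$. Rescale the domain by $r$ and the target by $r\mathcal E(r)^{1/2}$, subtracting constants as needed. By Lemma 2.3, every sequence $r_j\to0$ has a subsequence along which the rescalings converge strongly in each $H^1(D_R)$. The limit $(Z^*,U^*)$ is a nonconstant $0$-solution, which we call a tangent map. By (3.3), each associated map $F_m^*$ is either zero or a nonzero multiple of some $\chi_*^d$.

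*Step 3: tangent maps are harmonic.* Suppose that no $F_m^*$ is zero. Then each is injective near $w=1$. By the argument principle, injectivity on a small disc about $1$ persists for nearby $m$. Since $S$ is compact, all the $F_m^*$ are injective on a common disc about $1$.

Take real points $w\ne w'$ in this disc. There is a great circle in $S$ on which $h_m^*(w)=h_m^*(w')$; in the boundary case it is all of $S$. The continuous odd function $m\mapsto k_m^*(w)-k_m^*(w')$ has a zero on this circle, contradicting injectivity.

Hence $m^T\nabla Z^*=0$ for some $m$, and $Z^*$ is harmonic by (2.4) and (2.5). After odd reflection in the boundary case, $U^*$ is harmonic on $\mathbb C$.

*Step 4: conclusion.* Suppose first that $\nabla U^*(0)=0$ for every tangent map. Then $\mathcal E^*(\frac12)\le\frac14\mathcal E^*(1)$ for each of them. Thus $\limsup_{r\to0}\mathcal E(r/2)/\mathcal E(r)\le\frac14$, and $\Phi(r)\le\mathcal E(r)\to0$.

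Otherwise there are radii $r$ for which $\Phi(r)/\mathcal E(r)$ is arbitrarily small. Starting at such a radius, Lemma 3.1 and (3.1) give inductively
$$\Phi(\theta_1^kr)\le4^{-k}\Phi(r),\qquad|A(\theta_1^kr)|\ge|A(r)|-2\theta_1^{-1}\Phi(r)^{1/2}\ge\tfrac12\mathcal E(r)^{1/2}.$$
The second bound keeps Lemma 3.1 applicable, and the first proves the claim. ∎

**Corollary 3.1.** *There are $\theta_0,\varepsilon_0>0$ such that every normalized $\varepsilon$-solution with $\varepsilon\le\varepsilon_0\Phi(1)$ satisfies $\Phi(\theta)\le\frac14\Phi(1)$ for some $\theta\in[\theta_0,\frac12]$.*

*Proof.* Otherwise take counterexamples with $\theta_0=\varepsilon_0=1/j$. By Lemma 3.1, $\Phi_j(1)>\kappa$ for large $j$. Lemma 2.3 then yields a $0$-solution with $\Phi(\theta)\ge\kappa/4$ for all $\theta\le\frac12$, contrary to Lemma 3.2. ∎

### 3.3. Hölder continuity of the gradient

**Theorem 3.1.** *Every equilibrium belongs to $C^{1,\alpha}(\overline B)$ for some $\alpha>0$.*

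*Proof.* Near a point of $\Gamma$, take tubular coordinates $(\varphi_0,\varphi)\in\mathbb R\times\mathbb R^2$ built from an orthonormal normal frame. Then $\Gamma=\{\varphi=0\}$, and $D\varphi^TD\varphi=I-\tau\tau^T$ on $\Gamma$, where $\tau$ is the unit tangent.

On interior discs define $\mathcal E,\Phi,A$ using $X$. On half-discs centred on the boundary define them using $\varphi(X)$. Put
$$\omega(r)=\operatorname{osc}_{D_r}X+r\mathcal E(r)^{1/2}.$$
This tends to zero with $r$, uniformly in the centre $w_0$. Let $x_0=X(w_0)$. Rescale $X-\langle X\rangle_r$ and, in the boundary case, $D\varphi(x_0)^T\varphi(X)$ as in Step 2 above. By (2.3), the result is a normalized $C\omega(r)$-solution at $x_0$, unless $\mathcal E(r)=0$.

Either Corollary 3.1 applies, or $\Phi(r)\le C\omega(r)\mathcal E(r)$. In both cases there is $r'\in[\theta_0r,r/2]$ with
$$\Phi(r')\le\tfrac14\Phi(r)+C\omega(r)\mathcal E(r). \tag{3.4}$$
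Iterate from a small radius $r_0$ to obtain radii $r_k$. Put $b_k=|A(r_k)|+2\theta_0^{-1}\Phi(r_k)^{1/2}$, which is comparable to $\mathcal E(r_k)^{1/2}$. By (3.1) and (3.4),
$$b_{k+1}\le\big(1+C\omega(r_k)^{1/2}\big)b_k. \tag{3.5}$$
For small $r_0$ the factor is at most $\sqrt2$, so $\int_{D_r}|\nabla X|^2\le C(r/r_0)\int_{D_{r_0}}|\nabla X|^2$. Combining interior and boundary centres, Morrey's lemma gives $\omega(r)\le Cr^{1/2}$ at every centre. The product of the factors in (3.5) is now bounded. Hence (3.4) gives, for some $\alpha\in(0,1)$,
$$\mathcal E(r)\le C\mathcal E(r_0),\qquad\Phi(r)\le C(r/r_0)^{2\alpha}\mathcal E(r_0)\qquad(r\le r_0). \tag{3.6}$$
Thus $X$ is Lipschitz on $\overline B$ and $C^1$ in $B$.

Let $w$ be at distance $v$ from the flattened boundary. By (3.6), the root mean square oscillation of $\nabla\varphi(X)$ on the part of $B_r(w)$ inside the domain is at most
$$C\min\{(r/v)^\alpha,\ v^{1+\alpha}/r\}\quad\text{if }r\le v,\qquad Cr^\alpha\quad\text{if }r\ge v.$$
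Splitting at $r=v^{1+\alpha/2}$ bounds this by a positive power of $r$. By Campanato's criterion [10], $\nabla\varphi(X)$ is Hölder continuous up to the boundary.

We recover the last component as in the classical theory. The relation $X_w\cdot X_w=0$ is a quadratic equation for $\partial_w\varphi_0(X)$, with Hölder coefficients and positive leading coefficient. A continuous function on a convex set whose square is Hölder continuous is itself Hölder continuous, with half the exponent. Completing the square finishes the proof. ∎

## 4. Branch points and their properties

In this section we use the Gauss map to describe the zeros of $E=|X_u|^2$.

**Theorem 4.1 (Boundary regularity).** *Let $X$ be an equilibrium. Then $X\in W^{2,p}(B)$ and $n\in W^{1,p}(B)$ for some $p>2$. Near each $w_0\in\overline B$,*
$$X_w=(w-w_0)^{d-1}\Psi(w),\qquad\Psi\in W^{1,p},\quad\Psi(w_0)\ne0, \tag{4.1}$$
*for an integer $d\ge1$. Only finitely many points have $d\ge2$. Elsewhere $X$ is a $C^\infty$ immersion up to the boundary.*

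*Proof.* *Step 1: the set $\{E>0\}$.* Near a point of this set, the surface is a $C^{1,\alpha}$ graph. At a boundary point, its domain and Dirichlet data are smooth. Vertical variations show that the graph solves the Euler–Lagrange equation, which is elliptic by (1.2). So the graph is smooth by Schauder theory [11]. Its conformal parametrization $X$ is smooth by the Kellogg–Warschawski theorem in isothermal coordinates.

By (2.2), the normal component of (2.3) is
$$-\xi_u\cdot X_u-\xi_v\cdot X_v=E\,\gamma_x\cdot n.$$
Hence the principal curvatures satisfy $|a_1\kappa_1+a_2\kappa_2|\le C$, where $a_i\in[c,C]$ are the diagonal entries of $\gamma_{\nu\nu}$ in principal directions. Squaring gives $\kappa_1^2+\kappa_2^2\le-CK+C'$, where $K=\kappa_1\kappa_2$. Therefore
$$|\nabla n|^2\le-CKE+C',\qquad KE=n\cdot(n_u\times n_v)=-\tfrac12\Delta\log E. \tag{4.2}$$
On $\{v=0\}$ we have $E_v=-2X_{uu}\cdot X_v=-2E\,\mathbf k\cdot X_v$, where $\mathbf k$ is the curvature vector of $\Gamma$. Thus $|\partial_v\log E|\le C$ there.

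*Step 2: $n\in H^1$.* At a boundary point, extend $E$ and $n$ evenly in $v$. By Step 1, the function $\log E+C|w|^2+C|v|$ has Laplacian at least $c|\nabla n|^2$ on $\{E>0\}$. It is continuous with values in $[-\infty,\infty)$, so it is subharmonic on the whole disc.

Since $B$ is connected and $X$ is not constant, this function is not identically $-\infty$. Hence $\{E=0\}$ is a closed set of zero capacity. Local finiteness of the Riesz measure gives $\nabla n\in L^2$ off this set. Such sets are removable, so $n\in H^1(B)$.

*Step 3: $n\in W^{1,p}$.* In the interior put $N=n$. At the boundary put $N=R(X)n$, where $R(x)\in SO(3)$ is smooth and sends the tangent of $\Gamma$ to $(1,0,0)^T$. Then $N_1=0$ on $\{v=0\}$, and we extend $N$ by $N(\bar w)=\operatorname{diag}(-1,1,1)N(w)$. In both cases (4.2) gives, on a full disc,
$$|\nabla N|^2\le-C\,N\cdot(N_u\times N_v)+C'.$$
Multiply by $\eta^2$, where $\eta$ is a cutoff between concentric discs $B_r$ and $B_{2r}$. Split the undifferentiated factor $N$ into its mean $\overline N$ on $B_{2r}$ and $N-\overline N$.

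After integration by parts, the first term is at most $Cr^{-1}\int_{B_{2r}}|N-\overline N||\nabla N|$. For the second we use Wente's inequality [25]: on a disc,
$$\Big|\int f_1\det(\nabla f_2,\nabla f_3)\Big|\le C\prod_{i=1}^3\|\nabla f_i\|_{L^2}\qquad(f_1\in H_0^1\cap L^\infty,\ f_2,f_3\in H^1).$$
With the Sobolev–Poincaré inequality we obtain
$$\int_{B_r}|\nabla N|^2\le\frac Cr\Big(\int_{B_{2r}}|\nabla N|^{4/3}\Big)^{3/2}+C\Big(\int_{B_{2r}}|\nabla N|^2\Big)^{3/2}+Cr^2.$$
For small $r$, the middle term is an arbitrarily small multiple of $\int_{B_{2r}}|\nabla N|^2$. The Gehring–Giaquinta–Modica lemma [10, Ch. V] gives $\nabla N\in L^p_{\rm loc}$ for some $p>2$.

*Step 4: the expansion.* Choose a smooth vector field $\tau(x)$ with $0\ne\tau(X(w_0))\perp n(w_0)$, tangent to $\Gamma$ in the boundary case. Near $w_0$, let $\mathbf t_1$ be the normalized projection of $\tau(X)$ onto $n^\perp$, and let $\mathbf t_2=n\times\mathbf t_1$. This frame belongs to $W^{1,p}$.

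Conformality gives $X_w=F(\mathbf t_1-i\mathbf t_2)$ for a continuous scalar $F$. Since $\Delta X$ is normal, on $\{F\ne0\}$ we have
$$F_{\bar w}=bF,\qquad b=\tfrac12(\mathbf t_1-i\mathbf t_2)\cdot(\mathbf t_1+i\mathbf t_2)_{\bar w}\in L^p.$$
In the boundary case $F$ is real on $\{v=0\}$, and we extend $F$ and $b$ by Schwarz reflection.

Solve $\sigma_{\bar w}=b$ with $\sigma\in W^{1,p}$. Then $e^{-\sigma}F$ is continuous, and holomorphic off its zero set. By Radó's theorem it is holomorphic, and by Step 2 it is not identically zero. This proves (4.1). Compactness of $\overline B$ gives the remaining assertions. ∎

## 5. Application to minimizers

In this section $X$ is a minimizer. We first show that the sheets at a branch point coincide, and then exclude coinciding sheets by a global argument.

### 5.1. Two sheets at a branch point

Let $w_0=0$ have $d\ge2$ in (4.1). At a boundary point, monotonicity of the boundary values forces $d$ to be odd, so $d\ge3$.

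An orientation-preserving change of coordinates in $\mathbb R^3$ transforms $\nu$ linearly, and so preserves ellipticity. Choose local coordinates $(y,x_3)\in\mathbb C\times\mathbb R$ with $X(0)=0$ and $n(0)=(0,0,1)^T$. In the boundary case, let $\Gamma$ be the real $y$-axis. After a further linear change preserving these properties, the Lagrangian of graphs,
$$L(y,\psi,q)=\gamma\big((y,\psi),(-q,1)\big),$$
satisfies $L_{qq}(0)=I$.

By (4.1), the horizontal part of $X$ satisfies $dy=(T+o(1))(w^{d-1}dw)$, with $T$ real-linear and $\det T>0$. After Schwarz reflection in the boundary case, $y(w)$ is therefore quasiregular of local degree $d$, and $|y|$ is comparable to $|w|^d$. Thus $y=\zeta^d$ for a bi-Lipschitz local coordinate $\zeta(w)$.

The surface is consequently the graph of a function $\psi(r,\theta)$ over $y=re^{i\theta}$, $0<r<r_0$. In the interior case $\theta\in\mathbb R/2d\pi\mathbb Z$. In the boundary case we may take $0\le\theta\le d\pi$, with $\psi=0$ on both sides. The function $\psi$ is smooth and solves
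$$\mathcal N(\psi):=\Delta\psi+\mathcal A(y,\psi,\nabla\psi):\nabla^2\psi+\mathcal B(y,\psi,\nabla\psi)=0, \tag{5.1}$$
where $\mathcal A$ and $\mathcal B$ are smooth and $\mathcal A(0)=0$.

Since $n$ is Hölder continuous, $|\nabla\psi|\le Cr^\beta$ for some irrational $\beta\in(0,1)$. Rescaled $W^{2,p}$ and Schauder estimates on dyadic annuli then give
$$|\nabla^k\psi|\le C_kr^{1+\beta-k}\qquad(k\ge0). \tag{5.2}$$

Over the half-disc $\Omega=\{0<r<r_0,\ 0<\theta<\pi\}$ lie two sheets, which we write as
$$\psi(r,\theta)=\overline\psi-\delta,\qquad\psi(r,\theta+2\pi)=\overline\psi+\delta.$$
Subtracting their equations shows that $\delta$ solves a linear elliptic equation with smooth coefficients in $\Omega$, and that
$$|\Delta\delta|\le Cr^\beta\big(|\nabla^2\delta|+r^{-1}|\nabla\delta|+r^{-2}|\delta|\big). \tag{5.3}$$

The next lemma finds the same profile in $\delta$ whether the contact has finite or infinite order. The choice of points in the second case is in the spirit of Wiman–Valiron theory.

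**Lemma 5.1 (An exponential profile).** *Suppose $\delta\not\equiv0$. There are a half-strip $\Sigma=\{z=s+it:\ s<1,\ |t|<b\}$, holomorphic embeddings $y_j:\Sigma\to\Omega$ and real numbers $\sigma_j\ne0$ such that, with $\delta_j=\delta\circ y_j/\sigma_j$:*

*(a) $\delta_j\to\delta_*:=e^s\sin t$ in $H^1(\Sigma)$;*

*(b) $|y_j|$, $|y_j'|$ and $|\sigma_j|(|\delta_j|+|\nabla\delta_j|+e^s)/|y_j'|$ tend to zero uniformly on $\Sigma$;*

*(c) $y_j$ maps the ray $\{t=0,\ s\le0\}$ onto a segment or circular arc that ends at $0$ transversally to the real axis.*

*Proof.* For the maps below, $y_j\to0$ uniformly, while $y_j'/y_j$ and $y_j''/y_j'$ are bounded. Thus (5.3) becomes
$$|\Delta\delta_j|\le o(1)\big(|\nabla^2\delta_j|+|\nabla\delta_j|+|\delta_j|\big).$$
Interior $W^{2,4}$ estimates then bound the $C^{1,1/2}$ norm of $\delta_j$ on a disc of fixed size by its supremum on the doubled disc. By Lemma A.1 there are two cases.

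*Finite order.* Here $\delta=\operatorname{Re}(ay^\mu)+o(r^\mu)$ with $a\ne0$ and $\mu>1$. Since $\mu>1$, the leading term equals $a'r^\mu\sin\mu(\theta-\theta_*)$ for some $\theta_*\in(0,\pi)$ and $a'\ne0$. Take $b$ small and
$$y_j=j^{-1}e^{i\theta_*+z/\mu},\qquad\sigma_j=a'j^{-\mu}.$$
Then $|\delta_j-\delta_*|\le o(1)e^s$ on a larger half-strip, and the interior estimates give (a). Since $|\sigma_j|e^s/|y_j'|=C|y_j|^{\mu-1}$, (b) follows. Property (c) is clear.

*Infinite order.* Here $\delta=O(r^k)$ for every $k$. Use the coordinate $Y=-1/y$ on the half-plane $\operatorname{Im}Y\ge2/r_0$. For each $j$, the function $|\delta|(\operatorname{Im}Y)^j$ tends to zero at infinity, so it attains its maximum at some point $Y_j$.

By unique continuation, $\delta$ vanishes on no open set. Comparison with fixed points of large imaginary part shows that $\eta_j=\operatorname{Im}Y_j\to\infty$. Put
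$$y_j(z)=-\frac1{Y_j-i\eta_jz/j},\qquad\sigma_j=\delta(y_j(0)).$$
Maximality gives
$$\delta_j(0)=1,\qquad|\delta_j(z)|\le(1-s/j)^{-j}\quad(s\le j/2). \tag{5.4}$$
A subsequence converges in $C^1_{\rm loc}(\mathbb C)$ to a harmonic function $h$ with $h(0)=1$ and $|h|\le e^s$. The entire function $e^{-z}h_z$ is bounded, hence constant. It follows that $h=e^s\cos t$.

For $s\le0$, the bound in (5.4) is at most $(1+|s|)^{-1}$. The convergence therefore holds in $H^1$ on half-strips $\{s<1,\ |t|<R\}$. On such a half-strip,
$$|\delta_j|+|\nabla\delta_j|+e^s\le C(1-s/j)^{-j},\qquad|y_j'(z)|\ge|y_j'(0)|\,(1+|z|/j)^{-2}.$$
So the third quantity in (b) is at most
$$C\frac{|\sigma_j|}{|y_j'(0)|}=C\frac{|\nabla\delta(y_j(0))|}{|\nabla\delta_j(0)|}\longrightarrow0.$$
The first two are $O(1/\eta_j)$. Lines $t=\text{const}$ are vertical in the $Y$-plane, which gives (c). Translating $t$ by $\pi/2$ completes the proof. ∎

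### 5.2. The two sheets coincide

We use the cutting and regluing of Osserman [23] and Gulliver and Lesley [15]. Here the cut need not follow an intersection curve of the sheets. For area, a replacement of two overlapping sheets is also used in [9].

**Proposition 5.1.** *At every branch point, $\delta\equiv0$. A neighbourhood of the branch point in $\overline B$ is mapped onto a smooth embedded equilibrium surface that contains $X(w_0)$ in its interior.*

*Proof.* *Step 1: competitors.* Let $\mathsf c$ be a short arc as in Lemma 5.1(c). Let $\widehat\delta$ be a small function on $\Omega\setminus\mathsf c$ with bounded gradient, equal to $\delta$ on $\partial\Omega$, and with opposite traces on the two banks of $\mathsf c$. Replace the two sheets by $\overline\psi\mp\widehat\delta$, cut both along $\mathsf c$, and glue them crosswise. The heights match on the glued edges.

The new parameter domain is again a disc. Indeed, after a bi-Lipschitz change of the angular variable, the two cuts are radial segments of equal length in a polygonal neighbourhood of $\zeta=0$. Regluing splits the vertex $0$ into two vertices and merges the two tips into one. The result is a connected oriented polyhedral surface with the same boundary and the same Euler characteristic. It is therefore piecewise linearly homeomorphic to the polygon, by a map fixing the boundary.

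We obtain a Lipschitz competitor in $\mathcal C(\Gamma)$. Minimality gives
$$\int_\Omega\mathcal L(y,\widehat\delta,\nabla\widehat\delta)\ge\int_\Omega\mathcal L(y,\delta,\nabla\delta), \tag{5.5}$$
where
$$\mathcal L(y,a,q)=\sum_\pm L(y,\overline\psi\pm a,\nabla\overline\psi\pm q)-2L(y,\overline\psi,\nabla\overline\psi).$$
Since $L_{qq}(0)=I$, as $(y,a,q)\to0$ we have
$$\mathcal L(y,a,q)=(1+o(1))|q|^2+O(a^2+|a||q|). \tag{5.6}$$

*Step 2: lowering the energy.* Suppose $\delta\not\equiv0$, and apply Lemma 5.1. Choose $\phi\in C_c^\infty(\Sigma\cap\{s<0\})$ with
$$\int_\Sigma|\nabla\phi|^2-4\int e^s\phi(s,0)\,ds<0. \tag{5.7}$$
A small multiple of a nonnegative bump function centred on $\{t=0\}$ will do. Let $\chi$ be a cutoff with bounded derivatives that equals $1$ near the ray $\{t=0,\ s\le0\}$ and vanishes near $\partial\Sigma$. Put
$$\widehat\delta_j=(1-\chi)\delta_j+\chi\delta_*+\operatorname{sgn}(t)\,\phi.$$
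Its traces on the ray are $\pm\phi$. Define $\widehat\delta=\sigma_j\widehat\delta_j\circ y_j^{-1}$ on $y_j(\Sigma)$, and $\widehat\delta=\delta$ elsewhere. By (b) and (c), this function is admissible in (5.5), and (5.6) applies on $y_j(\Sigma)$.

Divide the difference of the two sides of (5.5) by $\sigma_j^2$. By (a), (b) and conformal invariance of the Dirichlet integral, it converges to
$$\int_{\Sigma\cap\{t\ne0\}}\Big(\big|\nabla(\delta_*+\operatorname{sgn}(t)\phi)\big|^2-|\nabla\delta_*|^2\Big).$$
Integration by parts on each side of $\{t=0\}$ shows that this is the negative number in (5.7). This contradicts (5.5), so $\delta\equiv0$.

By unique continuation, $\psi$ is $2\pi$-periodic in $\theta$. It is thus a single-valued solution on a punctured disc, and it is $C^{1,\beta}$ at $0$ by (5.2). Hence it is a weak, and then smooth, solution on the whole disc. ∎

### 5.3. Absence of branch points

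The last step uses the quotient surface of Gulliver, Osserman and Royden [16]; see also [13].

**Theorem 5.1 (Immersion up to the boundary).** *Under (1.2), every minimizer is a $C^\infty$ immersion of $\overline B$.*

*Proof.* By Theorem 4.1 it suffices to exclude branch points. That theorem and weak monotonicity also show that $X|_{\partial B}$ is injective.

If $w$ is an interior point or a boundary branch point, Theorem 4.1 and Proposition 5.1 provide a germ $\pi(w)$ of an oriented smooth equilibrium surface at $X(w)$. Let $M$ be the set of these germs, with the representing surfaces as charts. Unique continuation shows that $M$ is Hausdorff. Thus $M$ is a connected Riemann surface with a conformal immersion $\iota:M\to\mathbb R^3$. The map $\pi:B\to M$ is holomorphic, $X=\iota\circ\pi$, and $M\setminus\pi(B)$ is finite.

We claim that $\pi$ extends continuously from $\overline B$ to the one-point compactification $M\cup\{\infty\}$. Suppose that $\pi$ has a cluster value in $M$ at $w\in\partial B$. Take a coordinate disc $V$ about that value, with $\iota$ injective on the compact set $\overline V$. Since $X(w)\notin\iota(\partial V)$, the connected set $\pi(B\cap B_r(w))$ lies in $V$ for small $r$. There $\pi=(\iota|_{\overline V})^{-1}\circ X$, which proves the claim.

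The closed set $\mathcal P=\pi^{-1}(\infty)\subset\partial B$ contains no branch point. We distinguish three cases.

*Case 1: $\mathcal P=\partial B$.* There are no boundary branch points, so $X$ is injective on a collar of $\partial B$. The proper map $\pi:B\to M$ is then one-to-one over the complement of a compact set. It has degree one, so there are no interior branch points either.

*Case 2: $\mathcal P\ne\partial B$ and $\mathcal P$ has at least two points.* Take a component of $\partial B\setminus\mathcal P$. It has length less than $2\pi$, and it contains a point $e^{it_0}$ with $\pi(e^{it_0})\in\pi(B)$. Starting at an interior preimage, lift the path $\pi(e^{it})$ to a maximal path $\mathsf c:(t_1,t_2)\to B$. The local form $w\mapsto w^k$ of $\pi$ shows that $\mathsf c$ leaves every compact subset of $B$ at both ends.

Since $X(\mathsf c(t))=X(e^{it})$ and $X|_{\partial B}$ is injective, $\mathsf c$ is a simple arc from $e^{it_1}$ to $e^{it_2}$. Together with $\{e^{it}:t_2\le t\le t_1+2\pi\}$ it bounds a proper Jordan subdomain of $B$. On the boundary of this subdomain, $X$ traverses $\Gamma$ once with the given orientation. Composing $X$ with a Riemann map gives an element of $\mathcal C(\Gamma)$ of smaller energy. So this case cannot occur.

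*Case 3: $\mathcal P$ has at most one point.* Lift $\pi$ on the simply connected set $\overline B\setminus\mathcal P$ to a map $\widehat\pi$ into the universal cover $\widehat M$. Adding a point $\infty$ if $\widehat M$ is noncompact, we get a continuous map from $\overline B$ to a topological sphere. It is injective on $\partial B$, so $J=\widehat\pi(\partial B)$ is a Jordan curve. The degree of $\widehat\pi$ is $k+1$ over the domain $V$ to the left of $J$, and $k\ge0$ over the other domain.

If $k=0$, the holomorphic map $\widehat\pi$ is injective on $B$. Near a branch point it would identify distinct interior points, so there is none.

If $k\ge1$, then $V\subset\widehat M$. Let $F:B\to V$ be a Riemann map. By Carathéodory's theorem for free boundary arcs, $F^{-1}$ extends homeomorphically over $J\setminus\{\infty\}$, and maps it onto $\partial B$ or an open arc of $\partial B$. At the remaining points of $\partial B$, $F$ tends to $\infty$, where the lift $\widehat\iota$ of $\iota$ has the limit $X(\mathcal P)$. Thus $\widehat\iota\circ F$ is continuous on $\overline B$ and traverses $\Gamma$ weakly monotonically with the given orientation. The area formula gives
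$$W(\widehat\iota\circ F)\le W(X)/(k+1)<W(X).$$
Being conformal, this map lies in $H^1$, and hence in $\mathcal C(\Gamma)$. This contradicts minimality. ∎

## 6. Conclusions

Normalizing the surface energy matrix at two opposite normals gave an energy estimate and an odd family of quasiregular maps for every elliptic density. Both remain available at a straight boundary. From them we obtained $W^{2,p}$ regularity and finiteness of the branch set on the closed disc for all equilibria. For minimizers, a single comparison excluded contact of finite and of infinite order between sheets, and this led to smooth immersion up to the boundary. The proofs use smooth data and codimension one. They do not cover higher codimension, crystalline energies, or free contact lines on a substrate.

## Appendix A. An asymptotic alternative and its proof

**Lemma A.1.** *In the setting of Section 5.1, either $\delta=O(r^k)$ for every $k$, or $\delta=\operatorname{Re}(ay^\mu)+o(r^\mu)$ with $a\ne0$ and $\mu>1$.*

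*Proof.* Write $f=O_*(r^\mu)$ if $|\nabla^kf|\le C_kr^{\mu-k}$ for all $k\ge0$. Call a polynomial in $(y_1,y_2)$ *admissible* if it is $O(r^2)$ and, in the boundary case, vanishes on the real axis. Suppose that
$$\psi=P+f,\qquad P\text{ admissible},\qquad f=O_*(r^\mu),\qquad\mu\in\{1+\beta,\,1+2\beta,\dots\}. \tag{A.1}$$
By (5.2), this holds with $P=0$ and $\mu=1+\beta$.

Since $\mathcal A(y,\psi,\nabla\psi)=O_*(r^\beta)$, equation (5.1) gives
$$\Delta f=-\mathcal N(P)+O_*(r^{\mu+\beta-2}).$$
The function $\mathcal N(P)$ is smooth in $y$, and every polynomial is the Laplacian of a polynomial divisible by $y_2^2$. So there is an admissible $P'$ with
$$\Delta(f+P')=O_*(r^{\mu+\beta-2}).$$

Pass to $\zeta=y^{1/d}$, and reflect oddly in the boundary case. We use the following classical fact, obtained by expanding the Newton kernel (cf. [4]). If $\varrho>0$ is not an integer, a bounded function on a punctured disc with Laplacian $O(|\zeta|^{\varrho-2})$ equals a harmonic polynomial of degree less than $\varrho$, plus $O(|\zeta|^\varrho)$. Here $\varrho=d(\mu+\beta)$ is irrational. Therefore
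$$f+P'=\sum_{d<j<d(\mu+\beta)}\operatorname{Re}\big(a_jy^{j/d}\big)+O_*(r^{\mu+\beta}).$$
Terms with $j\le d$ are absent because $f+P'=O(r^{1+\beta})$. In the boundary case, each term vanishes on the sides by oddness. The derivative bounds for the remainder follow from estimates for the Laplacian on dyadic annuli.

If $a_j\ne0$ for some $j$ not divisible by $d$, take the least such $j$. Polynomials cancel in $\delta$, so
$$2\delta=\operatorname{Re}\big(a_j(e^{2\pi ij/d}-1)y^{j/d}\big)+o(r^{j/d}),$$
which is the second alternative. Otherwise the sum is an admissible polynomial, and (A.1) holds with $\mu+\beta$ in place of $\mu$. If this happens at every step, the first alternative holds. ∎
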